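\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{question}[theor]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Gbar}{\overline{G}}
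\newcommand{\bs}{\backslash}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Uniform superrigidity]{Uniform superrigidity from a single totally geodesic submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic real or complex hyperbolic lattice. For every $d$ we find finitely many totally geodesic submanifolds outside of which the following holds. If a Zariski dense representation of $\Gamma$ into a connected linear algebraic group of dimension at most $d$, over any field, is not Zariski dense on the fundamental group of one totally geodesic submanifold, then it has a Galois conjugate of the lattice embedding as a quotient. This strengthens the superrigidity theorems for rich representations of Baldi--Miller--Stover--Ullmo and of Maldague. One submanifold replaces infinitely many, the exceptional set depends neither on the representation nor on the field, and the target need not be reductive. The dependence on $d$ cannot be removed.
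\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Motivation}

By the superrigidity theorem of Margulis \cite{Mar}, an unbounded, Zariski dense representation of an irreducible higher rank lattice into an adjoint simple group over a local field extends to the ambient Lie group. Real and complex hyperbolic lattices can have many representations that do not extend, and Fisher \cite[Qtn.\ 3.15]{Fis} asked for conditions that single out those that do.

Building on \cite{BFMS,BFMS2,BU}, Baldi, Miller, Stover and Ullmo proposed a geometric condition. An unbounded, Zariski dense representation is \emph{geodesically rich} if it is not Zariski dense on the fundamental groups of infinitely many maximal totally geodesic submanifolds. They asked whether rich representations extend \cite[Qtn.\ 1.10]{BMSU}. Their main theorem \cite[Thm.\ 1.13]{BMSU} treats two cases over local fields of characteristic zero: simple targets satisfying a compatibility condition, and cohomologically rigid representations of complex hyperbolic lattices whose richness comes from complex submanifolds. Maldague \cite{Mal} recently removed the compatibility condition for real hyperbolic lattices, and for complex hyperbolic lattices when the target is a simple real group that is split or of rank one.

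These theorems concern one representation at a time. They say that a representation that does not extend loses Zariski density on only finitely many maximal submanifolds, but they do not restrict which ones. Since representations come in families, this finite set could move with the representation. We study the uniform problem.

\begin{question}\label{q:one}
Does loss of Zariski density on \emph{one} maximal totally geodesic submanifold of large volume force a representation to extend, with a threshold that is independent of the representation?
\end{question}

We show that it does, with a threshold depending only on the lattice and the dimension of the target. The result holds for all connected linear algebraic groups over all fields.

\subsection{Tautological quotients and the main theorem}

Let $G$ be $\PO_0(1,n)$ with $n\ge3$ or $\PU(1,n)$ with $n\ge2$, and let $X$ be its symmetric space. Let $\Gamma\subset G$ be a torsion-free arithmetic lattice and $S_\Gamma=\Gamma\bs X$. A \emph{geodesic submanifold} of $S_\Gamma$ is an immersed submanifold $Y=\Gamma_Y\bs\widetilde Y$ of finite volume, where $\widetilde Y\subsetneq X$ is a totally geodesic subspace of real dimension at least two and $\Gamma_Y$ is its stabilizer in $\Gamma$. We say that $Y$ lies \emph{outside} a set $\cE$ of geodesic submanifolds if it is contained in no member of $\cE$. Nothing is lost by assuming arithmeticity, since otherwise there are only finitely many maximal geodesic submanifolds \cite{BFMS,BFMS2}.

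Let $F\subset\C$ be the adjoint trace field of $\Gamma$, and let $\bG$ be the absolutely simple adjoint $F$-group with $\Gamma\subset\bG(F)$ \cite{Vin}. Thus $G=\bG(\R)^\circ$, except that $\PO_0(1,3)=\bG(\C)$ with $\bG$ a form of $\PGL_2$. Each embedding $\sigma$ of $F$ in a field $k$ gives a representation $\iota_\sigma:\Gamma\to{}^\sigma\bG(k)$, which we call \emph{tautological}.

\begin{defi}
A representation $\rho:\Gamma\to\bH(k)$ with Zariski dense image has a \emph{tautological quotient} if there are an embedding $\sigma:F\to\overline k$ and a homomorphism $\pi:\bH_{\overline k}\to{}^\sigma\bG$ of algebraic groups with $\pi\circ\rho=\iota_\sigma$. For a linear representation, $\bH$ is taken to be the Zariski closure of the image.
\end{defi}

In positive characteristic there are no tautological quotients.

\begin{theor}\label{thm:main}
For every $d\ge1$ there is a finite set $\cE_d$ of geodesic submanifolds of $S_\Gamma$ with the following property. Let $k$ be any field, $\bH$ a connected linear algebraic $k$-group with $\dim\bH\le d$, and $\rho:\Gamma\to\bH(k)$ a representation with Zariski dense image. Let $Y$ be a geodesic submanifold outside $\cE_d$, and let $\bH_Y$ be the Zariski closure of $\rho(\Gamma_Y)$.
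\begin{enumerate}
\item If $\bH_Y\ne\bH$, then $\rho$ has a tautological quotient.
\item If $\bH$ is semisimple and adjoint, then $\bH_Y$ contains every simple factor of $\bH_{\overline k}$ that is not a tautological quotient.
\end{enumerate}
\end{theor}

Every maximal geodesic submanifold of large enough volume lies outside $\cE_d$. If $G\ne\PO_0(1,3)$, then $\Gamma_Y$ is not Zariski dense in $\bG$, so the converse of (1) also holds. Hence (1) characterizes the representations that lose Zariski density on $Y$. For $\PO_0(1,3)$ the converse fails, because a Fuchsian lattice is Zariski dense in the complex group $\PGL_2$.

\subsection{Consequences and optimality}

The first consequence answers Question \ref{q:one}. It also covers the complex hyperbolic cases left open in \cite{BMSU,Mal}.

\begin{cor}\label{cor:extend}
Let $k$ be a local field, $\bH$ a connected adjoint $k$-simple group with $\dim\bH\le d$, and $\rho:\Gamma\to\bH(k)$ a representation with unbounded, Zariski dense image. If $\rho(\Gamma_Y)$ is not Zariski dense for one $Y$ outside $\cE_d$, then $\rho$ extends to a continuous homomorphism $G\to\bH(k)$.
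\end{cor}

The next two statements concern a fixed $Y$ and infinitely many representations, so they depend on the uniformity.

\begin{cor}\label{cor:determine}
Let $Y$ lie outside $\cE_{2d}$, and let $\bH$ be an adjoint simple group of dimension at most $d$ over an algebraically closed field $k$. Let $\rho,\rho':\Gamma\to\bH(k)$ be Zariski dense, and suppose that $\rho$ has no tautological quotient. If $\rho$ and $\rho'$ agree on $\Gamma_Y$, then $\rho=\rho'$.
\end{cor}

\begin{cor}\label{cor:finite}
For every $r$ there is $d$ such that, for each $Y$ outside $\cE_d$, the group $\Gamma_Y$ surjects onto all but finitely many of the noncongruence quotients of $\Gamma$ that are finite simple groups of Lie type of rank at most $r$.
\end{cor}

The bound on the dimension is necessary, even for simple real targets.

\begin{theor}\label{thm:sharp}
Every cocompact arithmetic lattice of simplest type in $\PO_0(1,n)$, $n\ge3$, has a torsion-free subgroup $\Gamma$ of finite index with the following property. For every geodesic submanifold $Y$ of $S_\Gamma$ there are $m>n+1$ and an unbounded, Zariski dense representation $\Gamma\to\PGL_m(\R)$ under which $\Gamma_Y$ fixes a point of projective space.
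\end{theor}

Since $\dim\PGL_m>\dim G$, these representations neither extend nor have a tautological quotient. Our proof of Theorem \ref{thm:main} is by compactness and gives no effective bound on $\cE_d$.

\subsection{Outline of the paper}

As in \cite{BFMS,BFMS2,BMSU}, a sequence of submanifolds produces an invariant measure on a bundle over $\Gamma\bs G$. The new difficulty is that the representation and the field vary with the submanifold. The representations may diverge, or converge to one that is reducible, bounded or tautological.

In Section \ref{sec:sections} we rule out the relevant invariant measures over complete valued fields. We use the normalizer argument of Bader and Furman \cite{BF} as adapted in \cite{BFMS,BFMS2}, and the spaces of seminorms of \cite{BDL}. A theorem of Benoist and Quint \cite{BQ} takes the place of compatibility. In Section \ref{sec:limits} we construct limit measures. Targets that are not semisimple lead to bundles with noncompact fibres. There we prevent escape of mass with the uniform spectral gap on closed orbits, a tool taken from \cite{EMV}.

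In Section \ref{sec:degen} we choose absolute values for which the representations have a nondegenerate limit. Rescaled limits of this kind go back to Morgan and Shalen \cite{MoSh}. The choice rests on Breuillard's height gap \cite{Bre} and the product formula, in the spirit of \cite{BB} and of the theory of globally valued fields \cite{BDHS}. Section \ref{sec:fixed} derives uniform fixed point statements, and Section \ref{sec:proof} deduces Theorem \ref{thm:main}. The remaining results are proved in Section \ref{sec:cor}.

\section{Dynamics background and invariant sections}\label{sec:sections}

Fix $o\in X$ with stabilizer $K$, and a connected noncompact almost simple subgroup $W\subset G$ such that $Wo$ is totally geodesic. Let $P=MAU$ be a minimal parabolic subgroup of $G$ with $A\subset W$. Put $U'=U\cap W$ and let $Z$ be the centre of $U$. The group $P$ is connected, and $P$ and $W$ generate $G$. In this section $\Gamma$ may be any lattice, so we are free to pass to subgroups of finite index.

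A \emph{section} of a Borel $\Gamma$-space $\Xi$ is a measurable map $\phi:G\to\Xi$ with $\phi(\gamma g)=\gamma\phi(g)$. It is \emph{$T$-invariant} if $\phi(gt)=\phi(g)$ for each $t\in T$. All such identities hold for almost every $g$. A constant section is a $\Gamma$-fixed point. By Moore's ergodicity theorem, if $T$ is closed and noncompact and $\Gamma$ acts trivially on a countably separated space, then all $T$-invariant sections of that space are constant. The following strengthening is well known; compare \cite{BG}.

\begin{lem}\label{lem:metric}
If $\Gamma$ acts isometrically on a separable metric space $\Xi$, then every $W$-invariant section of $\Xi$ or of $\Prob(\Xi)$ is constant. If such a section exists, $\Gamma$ has bounded orbits in $\Xi$.
\end{lem}

\begin{proof}
The group $G$ acts continuously and isometrically on the sections of $\Xi$, for the metric $\int_{\Gamma\bs G}\min(1,d(\phi,\psi))$. By Mautner's lemma, a point fixed by $A$ is fixed by $U$ and by its opposite, hence by $G$. This applies also to $\Prob(\Xi)$ with the Prokhorov metric. Finally, a ball of mass greater than $1/2$ for an invariant probability measure meets all of its translates.
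\end{proof}

\subsection{Sections of projective spaces}

Let $\KK$ be a field that is complete and separable for a nontrivial absolute value. Thus $\KK$ is nonarchimedean, or it is $\R$ or $\C$ with a power of the usual absolute value. Let $\Gbar$ be the group of real points of the adjoint real algebraic group with $\Gbar^\circ=G$.

\begin{defi}
A finite-dimensional representation $\rho:\Gamma\to\GL(V)$ over $\KK$ is \emph{admissible} if $\KK$ is nonarchimedean, or if $\KK$ is archimedean and the graph of $\rho$ is Zariski dense in $\Gbar\times H$, where $H$ is the real Zariski closure of $\rho(\Gamma)$.
\end{defi}

Admissibility passes to subgroups of finite index, subquotients and tensor constructions.

\begin{theor}\label{thm:const}
If $V$ is admissible, every $W$-invariant section of $\PP(V)$ is constant.
\end{theor}

We start with a linear version of \cite[Thm.\ 4.6]{BF}.

\begin{lem}\label{lem:normalizer}
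Let $V$ be a finite-dimensional representation of $\Gamma$ over $\KK$. Let $T\subset G$ be a closed noncompact subgroup, $T'$ a closed connected subgroup normalizing $T$, and $\ell$ a $T$-invariant section of $\PP(V)$. Then there are a finite-dimensional space $E$, a point $e\in\PP(E)$, a continuous homomorphism $\tau:T'\to\PGL(E)$, and a section $\Phi$ of the space of projective linear embeddings $\PP(E)\to\PP(V)$, such that
\[
\ell(g)=\Phi(g)e,\qquad \Phi(gx)=\Phi(g)\tau(x)\quad(x\in T').
\]
\end{lem}

\begin{proof}
A \emph{link} between $T$-invariant sections $\ell',\ell''$ of $\PP(V)$ is a measurable, $\Gamma$-equivariant, $T$-invariant family of linear isomorphisms $\ell'(g)\to\ell''(g)$. By ergodicity, a link is unique up to a constant scalar, and the span of finitely many invariant sections has constant dimension. Choose a maximal linearly independent family $\ell=\ell_1,\dots,\ell_r$ of $T$-invariant sections. Every $T$-invariant section lies in their sum, and its projection to each $\ell_j$ is zero or a link. So there are finitely many classes of linked sections. The group $T'$ permutes them by right translation, and it preserves each one because it has no proper subgroup of finite index.

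Let $\ell_1,\dots,\ell_s$ be the members of the family linked to $\ell$, with links $\theta_j:\ell\to\ell_j$. Put $E=\KK^s$, and let $\Phi(g)$ be induced by $(y_j)\mapsto\sum y_j\theta_j(v)$ for any nonzero $v\in\ell(g)$. The sections linked to $\ell$ are exactly the $\Phi e'$ with $e'\in\PP(E)$ constant. Hence $\Phi(gx)$ and $\Phi(g)$ have the same image for $x\in T'$. The element $\Phi(g)^{-1}\Phi(gx)$ is invariant under $\Gamma$ and $T$, so it is a constant $\tau(x)$. Then $\tau$ is a measurable homomorphism to a Polish group, and is therefore continuous.
\end{proof}

An \emph{Iwasawa subgroup} of a real reductive group is the solvable factor in an Iwasawa decomposition, including the split part of the centre. An algebraic subgroup is cocompact exactly when it contains an Iwasawa subgroup. An Iwasawa subgroup has exactly one fixed point in each real flag variety. We use two further results.
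\begin{itemize}
\item There is a probability measure on $\Gamma$, whose support generates $\Gamma$, for which the $K$-invariant measure on $G/P$ is stationary \cite{Fur,LyS}.
\item If a Zariski dense probability measure on a real reductive group $J$ has a stationary probability measure on $J/Q$, with $Q$ algebraic, then $J/Q$ is compact \cite{BQ}.
\end{itemize}

\begin{lem}\label{lem:iwasawa}
Let $H$ be a Zariski connected real algebraic group with unipotent radical $R$, and let $\rho:\Gamma\to H$ have Zariski dense graph in $\Gbar\times H$. Let $\phi$ be a $W$-invariant section of $(\Gbar\times H)/L$, with $L$ algebraic. Then there are subgroups $Q_g\subset H$, depending only on $gP$, such that for almost every $g$ the group $Q_g$ fixes $\phi(g)$ and its image in $H/R$ contains an Iwasawa subgroup.
\end{lem}

\begin{proof}
By Chevalley's theorem we may view $\phi$ as a section of $\PP(V)$, for a real algebraic representation $V$ of $\Gbar\times H$. Let $(T,T')$ be $(U',AZ)$ or $(Z,P)$, and let $\ell$ be any section of such a projective space that is invariant under $A$ and $T$. We claim that there is a $T'$-invariant section $\ell'$ of another such projective space with
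\begin{equation}\label{eq:stab}
\operatorname{Stab}_H(\ell'(g))^\circ\subset\operatorname{Stab}_H(\ell(g)).
\end{equation}

Take $E,e,\tau,\Phi$ from Lemma \ref{lem:normalizer}. Since $\ell$ is $A$-invariant, $\tau(A)$ fixes $e$. The group $T'\cap U$ is the derived group of the solvable group $A(T'\cap U)$, so $\tau$ is unipotent on it, hence polynomial. On the compact group $T'\cap M$, the graph of $\tau$ is a compact linear group, hence algebraic. Therefore
\[
\{(x,\tau(x)e):x\in T'\}=\{(uma,\tau(u)\tau(m)e):u\in T'\cap U,\ m\in T'\cap M,\ a\in A\}
\]
is semialgebraic of dimension $\dim T'$. Its real Zariski closure $\Omega\subset\Gbar\times\PP(E)$ has the same dimension and is invariant under every $(x,\tau(x))$. The fibres of $\Omega$ over points of $T'$ are thus isomorphic to each other, and so they are finite.

Put $\Omega(g)=(g,\Phi(g))\Omega\subset\Gbar\times\PP(V)$. Then $\Omega(gx)=\Omega(g)$ for $x\in T'$, and $\Omega(\gamma g)=\gamma\Omega(g)$. These varieties are translates of each other under $\Gbar\times\GL(V)$. Hence they are cut out by their equations of one fixed large degree. Those equations form a subspace of constant dimension in an algebraic representation of $\Gbar\times H$, and we let $\ell'(g)$ be its top exterior power. The stabilizer of $\ell'(g)$ in $H$ preserves the fibre of $\Omega(g)$ over $g$, a finite set containing $\ell(g)$. This proves \eqref{eq:stab}.

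Applying the claim twice gives a $P$-invariant section $\ell'$ such that $Q_g=\operatorname{Stab}_H(\ell'(g))^\circ$ fixes $\phi(g)$. Algebraic orbits are locally closed, so by ergodicity $\ell'$ takes values in one orbit $(\Gbar\times H)/Q$. We obtain a $\Gamma$-map $G/P\to(\Gbar\times H)/QR$. By the two results quoted above, its target is compact. So $QR/R$ contains an Iwasawa subgroup of $\Gbar\times H/R$, which is a product of Iwasawa subgroups of the two factors. Since $QR\cap H=(Q\cap H)R$ and $Q_g$ is conjugate to $(Q\cap H)^\circ$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:const}]
If $\KK$ is nonarchimedean, then $\PGL(E)$ is totally disconnected, so $\tau$ is trivial in Lemma \ref{lem:normalizer}. Taking $(T,T')=(U',Z)$ and then $(Z,P)$ shows that the section is $P$-invariant, hence constant. This is the argument of \cite{BFMS,BFMS2}.

Suppose that $\KK$ is archimedean. A complex line in $V$ determines a real line in $\bigwedge^2_\R V$, so we may take $\KK=\R$. We may also assume that $H$ is Zariski connected. The section takes values in one orbit $H/L$. Suppose that $L\ne H$. It suffices to enlarge $L$ to a proper algebraic subgroup for which the induced section $\phi$ of $H/L$ is constant, since this contradicts Zariski density. Let $R$ and $Q_g$ be as in Lemma \ref{lem:iwasawa}. If $Q_g$ has only one fixed point in $H/L$, then $\phi$ is $P$-invariant, hence constant.

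Assume first that $LR\ne H$. We may then divide by $R$ and assume that $H$ is reductive. By Lemma \ref{lem:iwasawa}, $H/L$ is compact. If $L$ is reductive, then $H/L$ is the orbit of a vector in a linear representation. The group $H$ is bounded on the span of this compact orbit, so it preserves a metric on $H/L$, and Lemma \ref{lem:metric} applies. If $L$ is not reductive, the Borel--Tits theorem lets us enlarge it to a proper parabolic subgroup. Then $Q_g$ has only one fixed point.

Assume now that $LR=H$. The group $(L\cap R)[R,R]$ is proper in $R$ and normal in $H$. Enlarge it to a normal subgroup $R'$ such that $R/R'$ is an irreducible $H/R$-module, and replace $L$ by $LR'$. Then $H$ acts affinely on $H/L=R/R'$. If the linear part is bounded, Lemma \ref{lem:metric} applies. Otherwise no nonzero vector of $R/R'$ has a bounded orbit under the linear part, so none is fixed by an Iwasawa subgroup. Again $Q_g$ has only one fixed point.
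\end{proof}

\subsection{Measures on seminorms}

The field $\KK$ need not be locally compact, so our limit measures will live on seminorms. Let $\cN(V)$ be the space of nonzero seminorms on $V^*$, with the topology of pointwise convergence. Seminorms are required to be ultrametric when $\KK$ is nonarchimedean.

The norms form a separable metric space for the distance $\sup|\log(q/q')|$, on which $\GL(V)$ acts isometrically. In the ultrametric case separability holds because the diagonalizable norms are dense. Closed balls are closed for pointwise convergence, so the two Borel structures on the norms agree. The same statements hold for norms up to scale. The condition $p|_D=0$ is closed in pairs consisting of a seminorm $p$ and a subspace $D$, and so the constructions below are universally measurable. See \cite{BDL} for a detailed treatment of these spaces.

\begin{prop}\label{prop:measures}
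Let $V$ be admissible.
\begin{enumerate}
\item If no nonzero vector of $V$ has a bounded orbit, then $\Prob(\cN(V))$ has no $W$-invariant section.
\item If $V$ is unbounded, is irreducible under every subgroup of finite index, and has $|\det\rho|=1$, then $\Prob(\cN(V)/\R_{>0})$ has no $W$-invariant section.
\end{enumerate}
\end{prop}

\begin{proof}
Let $g\mapsto m_g$ be such a section. For a seminorm $p$, put $E_p=(\ker p)^\perp\subset V$. Consider the subspaces $V'$ of least dimension with $m_g\{E_p\subset V'\}>0$. Distinct ones give essentially disjoint events, so those of maximal mass form a nonempty finite set. By ergodicity their number and dimension are constant. The product of their Pl\"ucker vectors defines a $W$-invariant section of the projectivization of a symmetric power of an exterior power of $V$. By Theorem \ref{thm:const} the finite set is constant.

Pass to a subgroup of finite index preserving one member $V'$, condition $m_g$ on $\{E_p\subset V'\}$, and replace $V$ by $V'$. The hypotheses persist, and now
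\begin{equation}\label{eq:proper}
m_g\{p:p(f)=0\}=0\quad\text{for every nonzero }f\in V^*.
\end{equation}
Let $p_1,p_2,\dots$ be independent with law $m_g$, and put $D_0=V^*$ and $D_j=D_{j-1}\cap\ker p_j$. By \eqref{eq:proper}, almost surely these spaces decrease strictly until they vanish. Thus, with $s=\dim V$, the maximum of $s$ independent samples is almost surely a norm. In case (1), its law is a $W$-invariant section of the probability measures on norms. By Lemma \ref{lem:metric}, $V$ is bounded, a contradiction.

In case (2), let $r$ be maximal such that $D_r\ne0$ with positive probability, and condition on this event. Almost surely each of $p_{r+1},\dots,p_{r+s}$ restricts to a norm on $D_r$. Choose representatives such that the supremum of $p_{r+j}/p_{r+1}$ on $D_r\smallsetminus\{0\}$ equals $1$ for every $j$. The norm $\max_jp_{r+j}$ is then well defined up to scale. Applying Lemma \ref{lem:metric} to its law shows that $\|\rho(\gamma)\|\,\|\rho(\gamma)^{-1}\|$ is bounded. Since $|\det\rho|=1$, the representation is bounded, again a contradiction.
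\end{proof}

\section{Limit measures along geodesic submanifolds}\label{sec:limits}

We say that a statement holds for \emph{almost all} $Y$ if it holds outside some finite set of geodesic submanifolds. A sequence $(Y_i)$ is \emph{generic} if each geodesic submanifold contains $Y_i$ for only finitely many $i$. There are countably many geodesic submanifolds. So a statement that does not hold for almost all $Y$ fails along a generic sequence.

Fix a generic sequence and write $\Gamma_i=\Gamma_{Y_i}$. After passing to a subsequence, $\widetilde Y_i=g_iWo$ for a fixed $W$ as in Section \ref{sec:sections}. The stabilizer of $Wo$ is $N=N_G(W)$, a compact extension of $W$. Let $\mu_i$ be the $N$-invariant probability measure on $\Gamma_i\bs g_iN$.

\begin{lem}\label{lem:equi}
The images of the $\mu_i$ in $\Gamma\bs G$ converge to the Haar probability measure.
\end{lem}

\begin{proof}
This is the argument of \cite[\S3]{BFMS} and \cite[\S8]{BFMS2}. It suffices to treat an arbitrary sequence of $W$-ergodic components. No horoball contains a complete geodesic, so every $W$-orbit meets a fixed compact set, and no mass escapes by \cite{DM}. By \cite[Thm.\ 1.1]{MS}, the limit of a convergent subsequence is homogeneous on a closed orbit $\Gamma\bs\Gamma gL$ with $W\subset L$, and the supports eventually lie in right translates of this orbit. If $L\ne G$, then $gLo$ is a proper totally geodesic subspace projecting to a geodesic submanifold. For infinitely many $i$, a lift of $Y_i$ lies within bounded distance of $gLo$, hence inside it. This contradicts genericity.
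\end{proof}

Let $\mathfrak g=\Lie(\bG)$, and fix a $\Gamma$-invariant $\Z$-lattice $\Lambda$ in the $\Q$-vector space $\mathfrak g(F)$. Since $\Gamma$ is arithmetic, it has finite index in the stabilizer $\Gamma^c$ of $\Lambda$ in $G\cap\bG(F)$.

We use property $(\tau)$ in its uniform form: the first eigenvalue of the Laplacian is bounded away from zero on all congruence arithmetic quotients of a fixed real or complex hyperbolic space. This rests on \cite{BS,Clo}. For its independence of the number field and the rational form, see \cite[\S6]{EMV} and \cite{Lev}. Fix $a\in A\smallsetminus\{1\}$.

\begin{lem}\label{lem:conc}
Let $u_i$ be measurable real functions on $Y_i$, viewed as functions on $\Gamma_i\bs g_iN$. Suppose that the laws of $u_i(xa)-u_i(x)$ under $\mu_i$ form a tight family. Then there are $c,C>0$ and $t_i\in\R$ such that $\mu_i\{|u_i-t_i|\le C\}\ge c$ for all $i$.
\end{lem}

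\begin{proof}
Let $\Gamma_i^c$ be the stabilizer of $\widetilde Y_i$ in $\Gamma^c$, and put $Y_i^c=\Gamma_i^c\bs\widetilde Y_i$. The Zariski closure of $\Gamma_i^c$ in $\operatorname{Res}_{F/\Q}\bG$ is a $\Q$-group whose real points are locally isomorphic to the product of $W$ and a compact group. The group $\Gamma_i^c$ contains the image of a congruence subgroup of the simply connected cover of its noncompact $\Q$-simple factor. So $Y_i^c$ is covered by a congruence quotient, and $\lambda_1(Y_i^c)$ is bounded below.

For a function $f$ on $Y_i^c$, the inner product $\langle f(\cdot\,a),f\rangle$ is the integral, against the spectral measure of $f$, of the values at $a$ of the spherical functions. These values are bounded away from $1$ when the eigenvalue is bounded away from $0$. Hence, for the normalized $L^2$-norms and a constant $C_0$ independent of $i$,
\begin{equation}\label{eq:gap}
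\Big\|f-\int f\Big\|\le C_0\|f(\cdot\,a)-f\|.
\end{equation}

The covering $\Gamma_i\bs g_iN\to\Gamma_i^c\bs g_iN$ has degree at most $D=[\Gamma^c:\Gamma]$. Let $v_i$ be the maximum of $u_i$ on its fibres. This is a function on $Y_i^c$, and its increments under $a$ are again tight. By \eqref{eq:gap}, there is $s_0>0$ such that $|\int e^{\sqrt{-1}sv_i}|^2\ge3/4$ for all $i$ and all $|s|\le s_0$. Averaging over $s$ gives
\[
\iint\frac{\sin\big(s_0(v_i(x)-v_i(y))\big)}{s_0(v_i(x)-v_i(y))}\,dx\,dy\ge\frac34.
\]
Thus $|v_i(x)-v_i(y)|\le2/s_0$ with probability at least $1/2$. By Fubini's theorem there is $t_i$ with $|v_i-t_i|\le2/s_0$ on a set of measure at least $1/2$. Since $u_i=v_i$ at some point of each fibre, we can take $C=2/s_0$ and $c=1/(2D)$.
\end{proof}

For a sequence $(z_i)$ in a metrizable $\Gamma$-space, its \emph{orbit limit set} is $\bigcap_j\overline{\bigcup_{i\ge j}\Gamma z_i}$.

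\begin{prop}\label{prop:limit}
Let $\cC$ be a compact metrizable space.
\begin{enumerate}
\item Suppose that $\Gamma$ acts continuously on $\cC$ and that $\Gamma_i$ fixes $z_i\in\cC$. Then $\Prob(\cZ_\infty)$ has a $W$-invariant section, where $\cZ_\infty$ is the orbit limit set of $(z_i)$.
\item Suppose that $\Gamma$ acts continuously on $\cC\times\R$, commuting with the translations of $\R$, and that $\Gamma_i$ fixes $z_i\in\cC\times\R$. Then there are $t_i\in\R$ such that the same conclusion holds for every subsequence of $(z_i-t_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cZ$ be $\cC$ or $\cC\times\R$, and let $\nu_i$ be the image of $\mu_i$ under $\Gamma_ig\mapsto\Gamma(g,z_i)\in\Gamma\bs(G\times\cZ)$. A vague limit of a subsequence is $W$-invariant and is supported on $\Gamma\bs(G\times\cZ_\infty)$. By Lemma \ref{lem:equi}, its projection to $\Gamma\bs G$ is at most Haar measure, so by ergodicity it is a multiple of Haar measure. If the limit is nonzero, disintegration gives the required section. In case (1) it is nonzero because $\cC$ is compact.

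In case (2), let $\mathcal D\subset G$ be the preimage of a strict Dirichlet fundamental domain in $X$, and define $\gamma(g)\in\Gamma$ by $g\in\gamma(g)\mathcal D$. The $\R$-coordinate $u_i(g)$ of $\gamma(g)^{-1}z_i$ defines a function on $Y_i$. When $\Gamma g$ ranges over a compact set, $\gamma(g)^{-1}g$ is bounded and $\gamma(ga)^{-1}\gamma(g)$ takes finitely many values. Each element of $\Gamma$ changes the $\R$-coordinate by a bounded amount, since $\cC$ is compact. So the increments of $u_i$ are tight, by Lemma \ref{lem:equi}. Take $t_i$ from Lemma \ref{lem:conc} and replace $z_i$ by $z_i-t_i$. Then every $\nu_i$ gives mass at least $c/2$ to a fixed compact set, and all limits are nonzero.
\end{proof}

\section{Limits of representations over varying fields}\label{sec:degen}

The data in Theorem \ref{thm:main} are defined over a finitely generated field, and its conclusions are unaffected by field extension. We therefore fix, in each characteristic, one countable algebraically closed field of infinite transcendence degree. Until the end of Section \ref{sec:proof}, the letters $k$ and $k_i$ denote these fields.

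Fix a finite symmetric generating set $B\ni1$ of $\Gamma$. In a representation of dimension $D$, the orbit of a vector $v$ has the same span as $B^Dv$. In particular, \emph{a matrix coefficient that vanishes on $B^D$ vanishes identically}. A representation is \emph{strongly irreducible} if it is absolutely irreducible on every subgroup of finite index. This holds for an irreducible representation over $k$ with connected Zariski closure.

\begin{lem}\label{lem:taut}
Let $\rho$ be a linear representation of $\Gamma$ over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item It has a tautological quotient if and only if some nonzero linear combination of matrix coefficients of $\Lambda$ is a regular function of $\rho(\gamma)$.
\item If the field is $\C$ and $\rho$ has no tautological quotient, then $\rho$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
After extension of scalars, $\Lambda$ becomes the sum of the irreducible modules ${}^\sigma\mathfrak g$. A tautological quotient exists exactly when one of these is a rational module for the Zariski closure of $\rho(\Gamma)$. This gives one direction of (1). Conversely, the right translates of a function as in (1) span a nonzero rational module that is a sum of modules ${}^\sigma\mathfrak g$.

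Suppose that $\rho$ is not admissible. By Borel density and the simplicity of $\Gbar$, the closure of its graph is the graph of an algebraic homomorphism $H\to\Gbar$ sending $\rho(\gamma)$ to $\gamma$. The complexification of $H$ is the Zariski closure of $(\rho,\overline\rho)(\Gamma)$, and it maps onto $\bG_\C$. The kernels of its two projections are commuting normal subgroups, so one of them has trivial image in $\bG_\C$. Thus $\rho$ or $\overline\rho$ has a tautological quotient, and then both do.
\end{proof}

Let $\rho_i:\Gamma\to\GL_m(k_i)$ be representations, and let $|\cdot|_i$ be absolute values on the $k_i$. We call $(\rho_i)$ a \emph{bounded sequence} if, for each $\gamma$, the entries of $\rho_i(\gamma)$ are bounded independently of $i$. These sequences of entries generate a countable ring $\cO\subset\prod k_i$. After passing to a subsequence, $|x|=\lim|x_i|_i$ exists for every $x\in\cO$. Let $\KK$ be the completion of the fraction field of $\cO/\{x:|x|=0\}$. We obtain a \emph{limit representation} $\rho$ on $V=\KK^m$. In all our applications $\rho$ is unbounded, so the absolute value of $\KK$ is nontrivial.

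\begin{lem}\label{lem:seminorm}
Let $(Y_i)$ be as in Section \ref{sec:limits}, and let $(\rho_i)$ be a bounded sequence with unbounded limit $V$. If each $\rho_i(\Gamma_i)$ fixes a nonzero vector, then $\Prob(\cN(V))$ has a $W$-invariant section. If each $\rho_i(\Gamma_i)$ preserves a line, then $\Prob(\cN(V)/\R_{>0})$ has one.
\end{lem}

\begin{proof}
View $\cO^m$ as row vectors, with its right action of $\Gamma$. For $t>0$ and $0\ne v\in k_i^m$, consider the function $p(f)=t|f_iv|_i$ on $\cO^m$. Let $\cZ$ be the closure of the set of all these functions in the space of nonzero functions $\cO^m\to[0,\infty)$. Write $\|p\|$ for the maximum of $p$ on the standard basis. For each $f$, the ratio $p(f)/\|p\|$ is bounded on $\cZ$. So $\cC=\cZ/\R_{>0}$ is compact and metrizable, and $\log\|p\|$ identifies $\cZ$ with $\cC\times\R$. The group $\Gamma$ acts on $\cZ$, and Proposition \ref{prop:limit} applies.

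It remains to identify a limit $p$ of such functions with $i\to\infty$. It satisfies the triangle inequality, and $p(xf)=|x|p(f)$ for $x\in\cO$. Hence it induces a seminorm on $V^*$. Every absolute value satisfies $|x+y|_i\le\max(1,|2|_i)\max(|x|_i,|y|_i)$, so this seminorm is ultrametric when $\KK$ is nonarchimedean.
\end{proof}

The next proposition is the source of the uniformity. It uses the height gap theorem in the following form \cite[Cor.\ 1.7]{Bre}. For every $D$ there are $r$ and $\varepsilon>0$ such that, if $\rho:\Gamma\to\GL_D(\overline\Q)$ has image that is not virtually solvable, then some element of $\rho(B^r)$ has an eigenvalue of absolute logarithmic Weil height greater than $\varepsilon$.

\begin{prop}\label{prop:height}
Let $m\ge2$, and let $\rho_i:\Gamma\to\GL_m(k_i)$ be strongly irreducible representations with no tautological quotient. After passing to a subsequence and conjugating, there are absolute values on the $k_i$ for which $(\rho_i)$ is a bounded sequence whose limit is unbounded, strongly irreducible and admissible.
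\end{prop}

\begin{proof}
A \emph{trace polynomial} $f$ is an integer polynomial in variables indexed by $\Gamma$. We write $f(i)$ for its value at the traces $\tr\rho_i(\gamma)$.

\emph{Heights.} By Burnside's theorem, $\rho_i(B^{m^2})$ spans the matrix algebra. After passing to a subsequence, there are $\gamma_1=1,\gamma_2,\dots,\gamma_{m^2}$ whose images form a basis for every $i$. So $\Delta(i)=\det(\tr\rho_i(\gamma_j\gamma_l))$ is nonzero. In this basis, the entries of left multiplication by $\rho_i(s)$, for $s\in B$, are fixed integer polynomials in $\Delta(i)^{-1}$ and the traces of elements of the sets $\gamma_jB\gamma_l$. The same is therefore true of each $\tr\rho_i(\gamma)$.

Take $r$ and $\varepsilon$ from the height gap in dimension $m^2$, and enlarge $r$ so that $B^r$ contains every $\gamma_jB\gamma_l$. Let $k_i'$ be the field generated by the eigenvalues of the elements of $\rho_i(B^r)$. The left multiplication representation is a multiple of $\rho_i$ defined over $k_i'$. Its image is not virtually solvable, by the Lie--Kolchin theorem, so $k_i'$ is infinite. Thus $k_i'$ is a number field, or a function field in one variable over some subfield, with one of the eigenvalues nonconstant.

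In both cases there is a product formula $\sum_vn_v\log|x|_v=0$ and a height $h(x)=\sum_vn_v\log^+|x|_v$. For number fields we use the usual archimedean absolute values, with weights of total mass one. Let $h_i>0$ be the largest height of one of our eigenvalues. In the number field case $h_i\ge\varepsilon$. We may assume that $h_i=h(\lambda_i)$ for an eigenvalue $\lambda_i$ of $\rho_i(\gamma_0)$, with $\gamma_0$ fixed.

Enumerate the trace polynomials as $f_1,f_2,\dots$. We have $h(x^{-1})=h(x)$, $h(xy)\le h(x)+h(y)$ and $h(x+y)\le h(x)+h(y)+\log2$, where the last term is absent for function fields. Hence $h(f_j(i))\le C_jh_i$ with constants $C_j\ge1$ independent of $i$.

\emph{Choice of a place.} Put
\[
\Theta_i(v)=\sum_{j\,:\,f_j(i)\ne0}2^{-j}C_j^{-1}\,\big|\log|f_j(i)|_v\big|.
\]
By the product formula, $\sum_vn_v\big|\log|x|_v\big|=2h(x)$ for $x\neq0$. So $\sum_vn_v\Theta_i(v)\le2h_i$. Call $v$ \emph{good} if it is nonarchimedean with $|\lambda_i|_v>1$, or archimedean with $\log|\lambda_i|_v\ge\varepsilon/2$. The good places contribute at least $h_i/2$ to $h(\lambda_i)$. Therefore some good place satisfies $\Theta_i(v)\le4\log|\lambda_i|_v$.

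Let $|\cdot|_i$ be the power of $|\cdot|_v$ with $\log|\lambda_i|_i=\varepsilon/2$. The exponent is at most one if $v$ is archimedean, so this is an absolute value. Extend it to $k_i$. For all $i$ and $j$,
\begin{equation}\label{eq:generic}
f_j(i)=0\qquad\text{or}\qquad\big|\log|f_j(i)|_i\big|\le2^{j+1}C_j\varepsilon.
\end{equation}

\emph{The limit.} By \eqref{eq:generic}, the left multiplication representations form a bounded sequence. Realize $\rho_i$ on an invariant subspace of $k_i^{m^2}$. Choosing a Pl\"ucker coordinate of largest absolute value gives a basis of this subspace whose entries have absolute value at most one, and which projects to the standard basis on $m$ of the coordinates. In these bases $(\rho_i)$ is a bounded sequence. Its limit $\rho$ is unbounded, since $\rho_i(\gamma_0^l)$ has an entry of absolute value at least $e^{l\varepsilon/2}/m$. By \eqref{eq:generic}, a trace polynomial vanishes at $\rho$ if and only if it vanishes at $\rho_i$ for all large $i$.

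Absolute irreducibility on a given subgroup of finite index is equivalent to the nonvanishing of one of finitely many determinants like $\Delta$. Hence $\rho$ is strongly irreducible.

Finally, suppose that $\rho$ is not admissible. Then $\KK$ is archimedean, and $k_i$ has characteristic zero for large $i$. By Lemma \ref{lem:taut} there is an identity
\[
\sum_j\beta_jb_j(\gamma)=\sum_l\alpha_lw_l(\gamma)\qquad(\gamma\in\Gamma),
\]
with $\beta\ne0$. Here the $b_j$ are linearly independent integer matrix coefficients of $\Lambda$, and the $w_l$ are monomials in the functions $\tr\rho(\gamma^{\pm1}\gamma_j)$. This is a homogeneous linear system in $(\alpha,\beta)$ over the ring generated by the traces of $\rho$. We may therefore take the $\alpha_l$ and $\beta_j$ to be values of trace polynomials. For each fixed $\gamma$, the corresponding identity for $\rho_i$ holds for large $i$, with $\beta(i)\ne0$. The difference of its two sides is a matrix coefficient of a representation whose dimension is independent of $i$. So for large $i$ the identity holds on all of $\Gamma$. By Lemma \ref{lem:taut}, $\rho_i$ has a tautological quotient, a contradiction.
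\end{proof}

\section{Uniform fixed point statements}\label{sec:fixed}

In each proof of this section we assume that there are counterexamples along a generic sequence $(Y_i)$, and we pass to subsequences freely.

\begin{lem}\label{lem:abelian}
For almost all $Y$, no nonzero homomorphism $\Gamma\to\R$ vanishes on $\Gamma_Y$.
\end{lem}

\begin{proof}
Take counterexamples $\varphi_i\to\varphi$ in the unit sphere $\cC$ of $\Hom(\Gamma,\R)$. Let $\Gamma$ act on $\cC\times\R$ by $\gamma(\psi,t)=(\psi,t+\psi(\gamma))$. Proposition \ref{prop:limit} gives a $W$-invariant section of $\Prob(\R)$ for the action by translations through $\varphi\ne0$. This contradicts Lemma \ref{lem:metric}.
\end{proof}

\begin{prop}\label{prop:lines}
Fix $m\ge2$. For almost all $Y$, the following hold for every field $k$ and every strongly irreducible representation of $\Gamma$ on $k^m$ with no tautological quotient.
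\begin{enumerate}
\item The group $\Gamma_Y$ preserves no line.
\item If $k$ has characteristic zero, every $\Gamma_Y$-equivariant homomorphism $\Lambda\to k^m$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The hypotheses and the conclusion depend only on the projective representation. Twist each counterexample $\rho_i$ by a character so that $\det\rho_i$ is trivial on a complement to the torsion subgroup of $H_1(\Gamma,\Z)$. Then $\det\rho_i$ takes values in roots of unity, and the limit from Proposition \ref{prop:height} has $|\det\rho|=1$. Lemma \ref{lem:seminorm} now contradicts Proposition \ref{prop:measures}(2).

(2) Let $V$ be the limit from Proposition \ref{prop:height}. It is irreducible and unbounded, so none of its nonzero vectors has a bounded orbit. The representations $\Hom(\Lambda,k_i^m)$ form a bounded sequence with limit $\Hom(\Lambda,V)$, and each has a nonzero $\Gamma_i$-fixed vector. If $\KK$ is nonarchimedean, then $\Lambda\otimes\KK$ is bounded, so no nonzero vector of $\Hom(\Lambda,V)$ has a bounded orbit. Then Lemma \ref{lem:seminorm} contradicts Proposition \ref{prop:measures}(1).

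If $\KK$ is archimedean, we may embed the $k_i$ in $\C$ so that $\rho_i\to\rho$ in $\GL_m(\C)$. Let $E=\Hom(\Lambda,\C^m)$. Apply Proposition \ref{prop:limit}(2) to $(\mathbb N\cup\{\infty\})\times(E\smallsetminus\{0\})$, where $\Gamma$ acts on the fibres through the $\rho_i$ and $\rho$, and the $\R$-coordinate is the logarithm of the norm. We get a $W$-invariant section $g\mapsto m_g$ of $\Prob(E\smallsetminus\{0\})$ for the limit action.

The real Zariski closure of $\Gamma$ in $\GL(\Lambda\otimes\R)$ is $\Gbar\times J$ with $J$ compact. Let $H$ be the real Zariski closure of $\Gamma$ in $J\times\GL_m(\C)$. It is reductive, and after passing to finite index it is Zariski connected. The kernel of $H\to\GL_m(\C)$ is compact and normal, so it is killed by any homomorphism $H\to\Gbar$ with Zariski dense image. Since $\rho$ is admissible, $\Gamma$ is therefore Zariski dense in $\Gbar\times H$.

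This group acts on $\Prob(E\smallsetminus\{0\})$ with locally closed orbits and algebraic stabilizers \cite[\S3.2]{Zim}. By ergodicity and Lemma \ref{lem:iwasawa}, $m_g$ is invariant under an Iwasawa subgroup of $H$. This subgroup is generated by unipotent and positive diagonalizable elements, so by Poincar\'e recurrence it fixes the support of $m_g$ pointwise. It acts trivially on $\Lambda\otimes\R$, and hence fixes a nonzero vector of $\C^m$. That vector has a bounded orbit, a contradiction.
\end{proof}

\begin{prop}\label{prop:affine}
Fix $m\ge1$. For almost all $Y$, the following holds for every field $k$. Let $\Gamma$ act affinely on $k^m$ with connected Zariski closure, and suppose that the linear part is irreducible with no tautological quotient. If $\Gamma_Y$ fixes a point, then so does $\Gamma$.
\end{prop}

\begin{proof}
Write the counterexamples as $\alpha_i(\gamma)w=\rho_i(\gamma)w+c_i(\gamma)$.

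\emph{Normalizing the cocycles.} Suppose that $(\rho_i)$ is a bounded sequence whose limit has no nonzero invariant vector. View cocycles as elements of $(k_i^m)^B$. The coboundaries of the limit project isomorphically onto some $m$ of the coordinates, and the same holds for $\rho_i$ when $i$ is large. Move the origin so that these coordinates of $c_i$ vanish. Then rescale so that a coordinate of largest absolute value equals $1$. The $\alpha_i$, viewed as linear representations on $k_i^{m+1}$, now form a bounded sequence. The limit cocycle is nonzero and vanishes in the chosen coordinates, so it is not a coboundary.

\emph{Unbounded limits.} Suppose in addition that the limit $V$ of $(\rho_i)$ is absolutely irreducible, unbounded and admissible. The limit of $(\alpha_i)$ is a nonsplit extension $0\to V\to\widetilde V\to\KK\to0$, possibly over a larger field. It is admissible, since a homomorphism to $\Gbar$ with Zariski dense image kills the unipotent radical. The vectors with bounded orbit form a submodule meeting $V$ trivially, and this submodule is zero because the extension does not split. Each $\Gamma_i$ fixes a nonzero vector of $k_i^{m+1}$, so Lemma \ref{lem:seminorm} contradicts Proposition \ref{prop:measures}(1). By Proposition \ref{prop:height}, this settles the case $m\ge2$.

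\emph{Characters.} Let $m=1$ and write $\chi_i=\rho_i$. If $\chi_i$ is trivial, then $\alpha_i(\Gamma)$ is an infinite abelian group and $\alpha_i(\Gamma_i)$ is trivial. Lemma \ref{lem:abelian} excludes this for large $i$. Otherwise $\chi_i$ has infinite image, by connectedness. So we may fix $s\in B$ such that no $\lambda_i=\chi_i(s)$ is a root of unity.

If $\lambda_i$ is not an algebraic integer in characteristic zero, choose a nonarchimedean absolute value with $|\lambda_i|_i=2$. If it is an algebraic integer, choose an embedding $k_i\subset\C$ with $|\lambda_i^2-1|\ge1$. Put $\delta_i=\max_{b\in B}\log|\chi_i(b)|_i$. If $\delta_i\ge\delta>0$ along a subsequence, raise the absolute values to the powers $\delta/\delta_i$. The limit is an unbounded character, and the previous paragraph applies.

We are left with $k_i\subset\C$ and $\delta_i\to0$. After normalizing the cocycles, $\alpha_i$ converges to an isometric action $\alpha(\gamma)w=\chi(\gamma)w+c(\gamma)$ on $\C$ with no fixed point and with $\chi^2\ne1$. The orbit $c(\Gamma)$ is therefore unbounded and lies in no real line. By Lemma \ref{lem:metric},
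\begin{equation}\label{eq:noplane}
\Prob(\C)\text{ has no $W$-invariant section for the action }\alpha.
\end{equation}

\emph{Nearly isometric actions.} Put $\eta_i(r)=\int_0^r(1+\delta_ix)^{-1}dx$. For $w\in\C$, define a function on $\Gamma$ by
\[
\psi_{i,w}(\gamma)=\eta_i\big(|\alpha_i(\gamma)^{-1}w|\big)=\eta_i\big(|w-c_i(\gamma)|/|\chi_i(\gamma)|\big).
\]
For $b\in B$ we have $|\alpha_i(b)w|=|w|+O(1+\delta_i|w|)$. Hence these functions have a common Lipschitz constant for the left-invariant word metric. The space of all functions with this Lipschitz constant has the form $\cC\times\R$, with $\cC$ compact and $\R$-coordinate $\psi(1)$. The group $\Gamma$ acts on it by left translation, and $\gamma\psi_{i,w}=\psi_{i,\alpha_i(\gamma)w}$.

Proposition \ref{prop:limit}(2) gives numbers $t_i$ and a $W$-invariant section of $\Prob(\cZ_\infty)$, where $\cZ_\infty$ consists of subsequential limits of functions $\psi_{i,w_i}-t_i$. Since $\psi_{i,w}\ge0$, the $t_i$ are bounded below.

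If $t_i\to t\in\R$, each such limit is $\gamma\mapsto|w-c(\gamma)|-t$ for some $w\in\C$. The point $w$ is unique, since $c(\Gamma)$ lies in no line, and it depends equivariantly on the function. This contradicts \eqref{eq:noplane}.

So we may assume that $t_i\to\infty$ and $e^{-\delta_it_i}\to\kappa\in[0,1]$. We may also assume that $\log|\chi_i|=\delta_i(\varphi+o(1))$ for a homomorphism $\varphi:\Gamma\to\R$, which is nonzero unless all $\delta_i$ vanish. Suppose that $\psi_{i,w_i}-t_i$ converges, and put $r_i=|w_i|$. Then $\eta_i(r_i)=t_i+O(1)$, so $r_i\to\infty$ and $(1+\delta_ir_i)^{-1}\to\kappa$. If $w_i/r_i\to\zeta$, then
\[
|w_i-c_i(\gamma)|/|\chi_i(\gamma)|-r_i=-\re(\overline\zeta c(\gamma))-\delta_ir_i\varphi(\gamma)+o(1+\delta_ir_i).
\]
On the relevant interval, $\eta_i'=(1+o(1))/(1+\delta_ir_i)$. So the limit function is
\[
\gamma\mapsto f(c(\gamma))-(1-\kappa)\varphi(\gamma),\qquad f(w)=y-\kappa\re(\overline\zeta w),
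\]
for some $y\in\R$ and $|\zeta|=1$. It determines the affine function $f$, and $\gamma$ acts by $f\mapsto f\circ\alpha(\gamma)^{-1}+(1-\kappa)\varphi(\gamma)$.

If $\kappa=0$, this is the action on $\R$ by translations through $\varphi\ne0$, contrary to Lemma \ref{lem:metric}. If $\kappa>0$, then $f$ determines $\zeta$, on which $\Gamma$ acts through $\chi$. By Lemma \ref{lem:metric} the law of $\zeta$ is invariant under $\chi(\Gamma)$, so its support has at least three points. Three independent samples $f_1,f_2,f_3$ thus have distinct values of $\zeta$ with positive probability. Three points of a circle are not collinear, so on this event there is a unique $w$ with $f_1(w)=f_2(w)=f_3(w)$. The conditional law of $w$ contradicts \eqref{eq:noplane}.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

All modules used below have dimension at most a number $m(d)$ that depends only on $d$. Let $\cE_d$ be the union of the exceptional sets of Section \ref{sec:fixed} for $m\le m(d)$. Fix $Y$ outside $\cE_d$ and write $\bL=\bH_Y$.

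\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Assume that $\rho$ has no tautological quotient. The same then holds for every quotient of $\bH$. We show that $\bL=\bH$.

\emph{Step 1: no nontrivial character of $\bH$ is trivial on $\bL$.} The image of $\Gamma$ under such a character would be an infinite, finitely generated abelian group. This contradicts Lemma \ref{lem:abelian}.

\emph{Step 2: in an $\bH$-module $E$ of dimension at most $m(d)$, every $\bL$-stable line is $\bH$-stable.} We may assume that the line generates $E$. Suppose that $\dim E\ge2$. By Proposition \ref{prop:lines}(1), a simple quotient of $E$ has dimension one. After twisting by a character, we get an invariant linear form $f$ and an $\bL$-fixed generator $v$ with $f(v)=1$. Dividing by a maximal proper submodule of $\ker f$, we may assume that $\ker f$ is simple.

Proposition \ref{prop:affine} gives an $\bH$-fixed point $v_0\in f^{-1}(1)$. Then $v-v_0$ is a nonzero $\bL$-fixed vector of $\ker f$. By Proposition \ref{prop:lines}(1) and Step 1, $\ker f$ is the trivial module. Hence $v$ is $\bH$-fixed and does not generate $E$, a contradiction.

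By taking exterior powers, the same statement holds for subspaces of modules of bounded dimension.

\emph{Step 3: $\bH$ is adjoint and simple.} Let $p$ be the characteristic. Suppose first that $\bL$ is proper and of positive dimension. If $p=0$ or $p>d$, then $\Lie(\bH)$ is irreducible, and the subspace $\Lie(\bL)$ contradicts Step 2. Only finitely many pairs $(k,\bH)$ remain. The group $\bL$ lies in a maximal proper closed subgroup: take a proper closed overgroup of largest dimension, and then the normalizer of its identity component. A simple algebraic group has finitely many conjugacy classes of maximal closed subgroups of positive dimension \cite[Cor.\ 3]{LiS}. By Chevalley's theorem they are stabilizers of lines in modules of bounded dimension, again contradicting Step 2.

Suppose next that $\bL$ is finite. If $p=0$, Jordan's theorem bounds the dimensions of the simple $\bL$-modules in terms of $d$. Each of the finitely many possible groups $\bH$ has a simple module of larger dimension, contradicting Step 2. If $p>0$, let $V$ be a nontrivial simple $\bH$-module of dimension at most $d$. By Step 2 it is simple over $\bL$, so as an $\bL$-module it is defined over some $\mathbb F_q$. It is then $\bL$-isomorphic to its Frobenius twist $V^{[q]}$. Step 2, applied to $\Hom(V,V^{[q]})$, shows that they are $\bH$-isomorphic. Their highest weights differ, a contradiction.

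\emph{Step 4: $\bH$ is reductive.} Let $\bH_1,\bH_2$ be two simple factors of the adjoint group. By Step 3 and Goursat's lemma, the image of $\bL$ in $\bH_1\times\bH_2$ is either everything or projects bijectively to both factors. Suppose the latter, and let $V$ be a nontrivial simple $\bH_2$-module of dimension at most $d$. A bijective homomorphism is purely inseparable. So some Frobenius twist $V^{[q]}$, with $q=1$ in characteristic zero, is $\bL$-isomorphic to a rational $\bH_1$-module $V'$. This gives an $\bL$-stable line in the simple module $\Hom(V',V^{[q]})$, contrary to Step 2.

A subgroup of a product of nonabelian simple groups that surjects onto every factor and every pair of factors is the whole product. So $\bL$ surjects onto the adjoint group and contains $[\bH,\bH]$. Step 1 now gives $\bL=\bH$.

\emph{Step 5: the general case.} Let $\bR$ be the unipotent radical. By Step 4, $\bR\bL=\bH$. Suppose that $\bL\cap\bR\ne\bR$. Then $\bR'=(\bL\cap\bR)[\bR,\bR]$ is proper in $\bR$ and normal in $\bH$. The homomorphisms $\bR\to\mathbb G_a$ that vanish on $\bR'$ form a nonzero rational $\bH$-module, on which $\bR$ acts trivially. Let $E$ be a simple submodule.

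The differential $E\to\Lie(\bR)^*$ is injective or zero. If it is zero, the characteristic is $p>0$ and every element of $E$ is a $p$-th power, and we replace $E$ by the simple submodule $E^{1/p}$. After finitely many steps the differential is injective, so $\dim E\le d$.

Evaluation gives a nonzero equivariant homomorphism $\theta:\bR\to E^*$ that vanishes on $\bL\cap\bR$. The image of the homomorphism
\[
\bR\rtimes\bL\longrightarrow E^*\rtimes\bH,\qquad(r,l)\longmapsto(\theta(r),rl)
\]
is a closed subgroup that projects bijectively onto $\bH$. It is therefore connected, and $\rho$ lifts to it with Zariski dense image. It acts affinely on $E^*$ and contains nonzero translations, so $\Gamma$ has no fixed point. But $\Gamma_Y$ fixes the origin. This contradicts Proposition \ref{prop:affine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By (1) we may assume that the characteristic is zero. Write $\bH=\bH'\times\bH''$, where $\bH''$ is the product of the tautological factors. By (1), $\bL$ surjects onto $\bH'$, so $\bL\cap\bH'$ is a product of simple factors. Suppose that it omits a factor $\bH_1$ of $\bH'$. Then the surjection $\bL\to\bH_1$ factors through the image of $\bL$ in $\bH''$. So $\Lie(\bH_1)$ is a $\Gamma_Y$-subquotient of $\Lie(\bH'')$, which is a sum of direct summands of $\Lambda\otimes k$.

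The $\Gamma_Y$-module $\Lambda\otimes k$ is semisimple, since the Zariski closure of $\Gamma_Y$ is reductive, as in the proof of Lemma \ref{lem:conc}. Hence there is a nonzero $\Gamma_Y$-equivariant map $\Lambda\to\Lie(\bH_1)$. This contradicts Proposition \ref{prop:lines}(2).
\end{proof}

\section{Proofs of the corollaries and of Theorem \ref{thm:sharp}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:extend}]
Write $\bH=\operatorname{Res}_{k'/k}\bH'$ with $\bH'$ absolutely simple. By Theorem \ref{thm:main}, the characteristic is zero and $\rho:\Gamma\to\bH'(k')$ becomes isomorphic to some $\iota_\sigma$ over a finite extension of $k'$. Since $\Gamma$ is arithmetic, $\iota_\sigma$ is bounded unless the field is archimedean and $\sigma$ is the inclusion $F\subset\C$ or its complex conjugate. So $\rho$ extends to a continuous homomorphism $G\to\bH'(\C)$. If $k'=\R$, its image lies in $\bH'(\R)$ by Borel density.
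\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:determine}]
The Zariski closure of $(\rho,\rho')(\Gamma)$ is either $\bH\times\bH$ or projects bijectively to both factors. The image of $\Gamma_Y$ lies in the diagonal, so Theorem \ref{thm:main}(2) excludes the first case. In the second case the closure is connected and has no tautological quotient. By Theorem \ref{thm:main}(1) it lies in the diagonal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $\bH$ be a split adjoint simple group scheme over $\Z$. Call a family of proper closed subgroups of its geometric fibres \emph{bounded} if they are defined by equations of bounded degree. We use two results of Larsen and Pink \cite[Thm.\ 0.5 and \S3]{LP}, in which $\Phi$ denotes a Frobenius map, possibly twisted. First, no member of a given bounded family contains $(\bH^\Phi)^{\mathrm{der}}$ once this group is large enough. Second, there is a bounded family such that every finite subgroup contained in none of its members lies between $(\bH^\Phi)^{\mathrm{der}}$ and $\bH^\Phi$ for some $\Phi$.

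Let $d$ be twice the largest dimension of a simple group of rank at most $r$, and fix $Y$ outside $\cE_d$. Suppose that there are infinitely many exceptional quotients. Their orders tend to infinity. We may realize them as the images of representations $\rho_j:\Gamma\to\bH(\overline{\mathbb F}_{p_j})$, each image of the form $(\bH^\Phi)^{\mathrm{der}}$, with $\bH$ fixed. Let $\rho:\Gamma\to\bH(k)$ be their ultraproduct along a nonprincipal ultrafilter, and let ``most $j$'' refer to this ultrafilter. By the first result, $\rho$ is Zariski dense.

If $\rho$ were tautological, the entries of $\rho(\gamma)$ would be polynomials over $k$ in the entries of $\gamma$ acting on $\Lambda$. These are identities between matrix coefficients, so they can be tested on a finite subset of $\Gamma$, and they would hold for most $\rho_j$. Then $\rho_j$ would factor through the action on $\Lambda/p_j\Lambda$ and give a congruence quotient. So $\rho$ is not tautological, and $\rho(\Gamma_Y)$ is Zariski dense by Theorem \ref{thm:main}.

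By the second result, for most $j$ there is $\Phi_j$ with $(\bH^{\Phi_j})^{\mathrm{der}}\subset\rho_j(\Gamma_Y)\subset\bH^{\Phi_j}$. The ultraproduct $\rho'$ of the $\Phi_j\circ\rho_j$ agrees with $\rho$ on $\Gamma_Y$, and in particular is Zariski dense. By Corollary \ref{cor:determine}, $\rho'=\rho$. Hence $\rho_j(\Gamma)\subset\bH^{\Phi_j}$ for most $j$. Since $\rho_j(\Gamma)$ is perfect, it equals $\rho_j(\Gamma_Y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We bend a permutation representation, in the sense of Johnson and Millson \cite{JM}. Convex cocompact subgroups of the lattice are separable \cite{BHW}. Consequently, any compact subset of the corresponding cover embeds in an intermediate finite cover \cite{Sco}.

We may assume that the lattice is torsion-free. Let $C$ be a subgroup acting cocompactly on a hyperplane $\widetilde\Sigma$ and preserving its sides. Let $t$ be a high power of an element whose two fixed points lie on opposite sides of $\widetilde\Sigma$. By Klein's combination theorem, $\Gamma'=C*\langle t\rangle$ is convex cocompact of infinite index. In $\Gamma'\bs X$ the hypersurface $\Sigma=C\bs\widetilde\Sigma$ is embedded and two-sided, and $t$ is represented by a loop that crosses it exactly once. By separability the same holds in $S_\Gamma$ for some $\Gamma\supset\Gamma'$ of finite index. This is the required lattice.

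Let $Y$ be a geodesic submanifold of $S_\Gamma$. Both $\Gamma'$ and $\Gamma_Y$ have nonempty domains of discontinuity. Choose small half-spaces $D'$ and $D_Y$ over these domains, and $g\in\Gamma$ with $g(X\smallsetminus D_Y)\subset D'$. Then $\Gamma'*g\Gamma_Yg^{-1}$ is convex cocompact of infinite index, and $\Sigma$ and $Y$ have disjoint lifts to its quotient. By separability, there is a finite cover of $S_\Gamma$ of degree $m>n+1$ in which $\Sigma$ and $Y$ have disjoint lifts of degree one, and $t$ lifts to a loop through the lift of $\Sigma$.

Let $\rho_0$ be the permutation representation on the sheets. Use a basis $e_1,\dots,e_m$ in which $e_1$ corresponds to the lift of $\Sigma$. Put
\[
u_j=e_j+\sum_le_l,\qquad E_{jl}=u_j\otimes e_l^*,\qquad z=1+E_{11}.
\]
The matrix $z$ commutes with $\rho_0(\Gamma')$, and it is diagonalizable with eigenvalues $3,1,\dots,1$. Cut the local system of $\rho_0$ along $\Sigma$ and reglue it by $z$. The new monodromy $\rho$ agrees with $\rho_0$ on loops that do not cross $\Sigma$, and $\rho(t)=\rho_0(t)z$. The lift of $Y$ defines a flat section over $Y$ whose values along $\Sigma$ are vectors $e_j$ with $j\ne1$. These are fixed by $z$, so $\rho(\Gamma_Y)$ fixes a nonzero vector.

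We have $\rho(t)^{m!}=z^{m!}$. So $\rho$ is unbounded in $\PGL_m(\R)$, and its Zariski closure contains the one-dimensional torus through $z$, whose Lie algebra is spanned by $E_{11}$. The closure therefore contains $\rho_0(\Gamma)$, and by transitivity its Lie algebra contains every $E_{jj}$. For $j\ne l$,
\[
[E_{jj},E_{ll}]=E_{jl}-E_{lj},\qquad[E_{jj},E_{jl}-E_{lj}]=2(E_{jl}+E_{lj}-E_{jj}).
\]
So the Lie algebra contains every $E_{jl}$. These span $\mathfrak{gl}_m$, and $\rho$ is Zariski dense.
\end{proof}

\end{document}
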